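\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\fin{\nolinebreak\hfill$\Box$\medskip}
\def\proof{{\noindent\it Proof: }}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathbf{H}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf\LARGE Zak's conjecture on higher normality\\[1mm] in large dimension}

\vskip1cm
\noindent{\large\bf Introduction:}

Let $X$ be a smooth connected subvariety of the complex projective space
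$\PP^N$, of dimension $n$ and codimension $c\geq2$. It is $k$-normal when the
hypersurfaces of degree $k$ cut out a complete linear system on it, that is,
when $H^1(\II_X(k))=0$. Zak conjectured (Cf the introduction of \cite{dPM})
that
\begin{equation}\label{zak}
H^i(\II_X(j))=0\quad\mbox{for } i\geq1,\ j\geq0,\ i+j<\frac{n}{c-1}.
\end{equation}
The main case $i=1$ says that $X$ is $k$-normal as soon as $n>(k+1)(c-1)$. For
$k=1$ this is his theorem on linear normality \cite{Z}. The projected Severi
varieties and the Palatini threefold lie on the boundary $n=(k+1)(c-1)$. So does
the singular threefold which De Poi and Mezzetti \cite{dPM} and Han \cite{Han}
attach to a Fano $4$-fold of genus $9$.

\begin{description}
\item[\sc Notations:] \ \\
{\it The hyperplane class is $h$, and $\NN$ is the normal bundle of $X$. A
bundle of rank $s$ has roots $\beta_1,\dots,\beta_s\in\CC$ if its total Chern
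class is $\prod(1+\beta_ih)$. We always assume $n\geq3c$. By Barth's theorem
\cite{Ba}, $H^i(X,\CC)=H^i(\PP^N,\CC)$ for $i\leq n-c$, so $\NN$ has roots
$b_1,\dots,b_c$.}
\end{description}

\begin{abstract}
We prove that in each codimension, Zak's conjecture on $k$-normality holds
outside a finite number of dimensions: {\it there is an integer $n_0(c)$ such
that for $n\geq n_0(c)$, the variety $X$ is $k$-normal for all $k\geq0$ with
$n>(k+1)(c-1)$} (theorem \ref{main}). No assumption is made on the degree of
$X$, on its equations or on its secant lines.

For $c\geq3$ we obtain more. In large dimension, the vanishing (\ref{zak}) holds
for every odd $i$, and it remains true on the boundary (theorem \ref{odd}). If
$n\geq k(c-1)+C(c)$, then $H^i(\II_X(j))=0$ for all $i\geq1$, $j\geq0$ with
$i+j\leq k$, and the ideal of $X$ agrees up to degree $k$ with the ideal of a
complete intersection whose degrees are roots of $\NN$ (theorem
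\ref{structure}). The constants $n_0(c)$ and $C(c)$ are not effective. We do not
settle the dimensions below $n_0(c)$, nor the even values of $i$ when $i+j$ is
within a bounded distance of $n/(c-1)$.

In codimension $2$, quadratic normality for large $N$ is due to Peternell, Le
Potier and Schneider \cite{PLS} and to Ein \cite{E}, and bounds for
$k$-normality were given by Ran \cite{R2} and by Alzati and Ottaviani \cite{AO}.
Brandigi \cite{Br} treated any codimension, with $n$ of the order of $ck^2$,
assuming that the $(k+1)$-secant lines fill $\PP^N$. That assumption fails when
$\NN$ has a root among $1,\dots,k$, and these roots are the main difficulty
here. Fedorov \cite{F} recently produced equations from the roots of $\NN$ when
$\deg X<n$.

In section 1, the secant lines through a point turn an integral root into a
nowhere vanishing section on a subvariety. In section 2 we invert $h$ in Hodge
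cohomology, so that Atiyah classes become operators whose eigenvalues are roots.
This is in the spirit of Hartshorne's proof of Barth's theorem \cite{Ha}, and we
let $n$ grow by means of an ultraproduct, as Erman, Sam and Snowden do in
\cite{ESS}. In section 3 these eigenvalues are used to compare the conormal
bundle with the Beilinson monad of the ideal. The equations are constructed in
section 4, and section 5 deals with normality.
\end{abstract}

\section{Construction of a section from the secant lines}

\subsection{Complete intersections containing $X$}

We call {\it envelope} of $X$ a scheme $Y=\{F_1=\dots=F_r=0\}$, where the $F_i$
are forms vanishing on $X$ whose differentials are independent at every point of
$X$. The case $r=0$, $Y=\PP^N$ is allowed. Every subvariety of $\PP^N$ of
dimension at least $c$ meets $X$, and $Y$ is smooth along $X$. Hence $Y$ is an
integral complete intersection, and its singular locus has dimension less than
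$c$.

\begin{description}
\item[\sc Notations:] \ \\
{\it We put $a_i=\deg F_i$, $J=\II_X/\II_Y$ and $A=J/J^2$. The bundle $A$ on $X$
has rank $\rho=c-r$, and with $W=\bigoplus\OO_X(-a_i)$ there is an exact
sequence
$$0\to W\to\NN^\vee\to A\to0 .$$
So the $a_i$ are roots of $\NN$, and the remaining ones are the roots of
$A^\vee$. We write $a(Y)$ for the least positive integer which is a root of
$A^\vee$, with $a(Y)=\infty$ if there is none. Finally
$$m_j=N-1-\sum a_i-j(\rho-1).$$}
\end{description}

\subsection{The incidences}

Assume $Y\neq X$. Take a point $o\in Y-X$, and coordinates $(y:t)$ with
$y\in\CC^N$ such that $o=(0:1)$. For $j\geq0$, let $D_j\subset\PP^{N+j-1}$ be
the scheme of the $(y:t_1:\dots:t_j)$ such that the $F_i(y,t)$ vanish
identically in $t$, and $g=\prod_l(t-t_l)$ divides $G(y,t)$ for every form $G$
vanishing on $X$. As $o\notin X$, we have $y\neq0$ on $D_j$. So a point of $D_j$
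is a line $\ell\subset Y$ through $o$, with an ordered divisor
$\Gamma\subset\ell\cap X$ of degree $j$.

Choose $G_1,\dots,G_\rho$ generating $J$ near $\Gamma$. Locally, $D_j$ is
defined by the $\sum a_i$ coefficients of the $F_i(y,t)$ and the $j\rho$
coefficients of the remainders of the $G_i(y,t)$ modulo $g$. Hence all its
components have dimension at least $m_j$.

Let $j\geq1$, let $\Lambda\to D_j$ be the family of the lines $\ell$, and let
$u:\Lambda\to Y$ be the natural map. Division by $g$ gives a map
\begin{equation}\label{division}
u^*J(j)\to\OO_\Lambda .
\end{equation}
The morphism $x=(y:t_1):D_j\to X$ is finite, because $x^*\OO(1)=\OO(1)$.
Restricting (\ref{division}) to the section $t=t_1$, we get
$$v_j:x^*A(j)\to\OO_{D_j}.$$
The zero set of $v_j$ is identified with $D_{j+1}\cap\{t_{j+1}=t_1\}$. The top
Chern class of $x^*A^\vee(-j)$ is $\prod(b-j)\,h^\rho$, where $b$ runs through
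the roots of $A^\vee$.

\begin{remark}\label{fill}
If $N-1-k(c-1)\geq c$ and none of $1,\dots,k$ is a root of $\NN$, then a
$(k+1)$-secant line passes through every point $o\notin X$.
\end{remark}
\proof Take $Y=\PP^N$, so that $D_1=X$. If $j\leq k$ and $D_j$ is not empty, it
has dimension at least $c$. So $v_j$ vanishes somewhere, and $D_{j+1}$ is not
empty. \fin

This count goes back to Ran \cite{R1}. The next lemma is a version of the
general projection theorem of Gruson and Peskine \cite{GP}. We prove it by the
freeness argument of \cite{R3}.

\begin{lemma}\label{smooth}
Let $o$ be general in $Y$. At every point whose line misses the singular locus
of $Y$, the scheme $D_j$ is smooth of dimension $m_j$. If $j\geq2$ and $t_1=t_j$
at this point, then $D_j\cap\{t_1=t_j\}$ is smooth there, of dimension $m_j-1$.
\end{lemma}
\proof Consider the pairs $(\ell,\Gamma)$, where $\ell$ is a line in the smooth
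locus of $Y$ and $\Gamma\subset\ell\cap X$ is a divisor of degree $j$. Cut their
parameter space into finitely many smooth pieces on which the multiplicities of
$\Gamma$ are constant. We may assume that for each piece, $o$ is a regular value
of the map from the universal line to $Y$.

Let $(\ell,\Gamma)$ be such a pair with $o\in\ell$. Let $E$ be the quotient of
$A^\vee_{|\Gamma}$ by the image of $T_\ell$, and let $N'$ be the kernel of the
surjection $N_{\ell/Y}\to E$. Along a piece, near a point $\tau$ of multiplicity
$\mu$ in $\Gamma$, each $G_i$ stays divisible by $(t-\tau)^\mu$, with $\tau$
moving. So the variation of $(G_i)$ is a scalar multiple of $(\partial_tG_i)$
modulo $(t-\tau)^\mu$. This means that the sections of $N_{\ell/Y}$ given by the
tangent vectors to the piece lie in $N'$. They span the fiber at $o$, hence
$H^1(N'(-o))=0$. It follows that $H^1(N_{\ell/Y}(-o))=0$, and that
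$H^0(N_{\ell/Y}(-o))\to E$ is onto.

Now work in a chart where one coordinate of $y$ is $1$. The variations of $y$
form the space $H^0(N_{\ell/\PP^N}(-o))$. The vanishing of
$H^1(N_{\ell/Y}(-o))$ says that the first $\sum a_i$ equations of $D_j$ have
independent differentials, with kernel $H^0(N_{\ell/Y}(-o))$. The differential
of the remainders takes its values in $A^\vee_{|\Gamma}$, and maps this kernel
onto $E$.

Translating together all the $t_l$ equal to $\tau$ gives the vector
$(\partial_tG_i)$ supported at $\tau$. It is killed by $t-\tau$, so these
vectors span over $\CC$ the image of $T_\ell$. Thus all the equations have
independent differentials, and they remain independent on the variations which
preserve the equalities between the $t_l$. \fin

\begin{proposition}\label{section}
Assume that $a=a(Y)$ is finite and $m_a\geq3c$, and let $o$ be general in $Y$.
There are a smooth projective variety $M$ of dimension $m_a-c$, a finite
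morphism $x:M\to X$ and a surjection $v:x^*A(a)\to\OO_M$ such that the induced
map
$$H^q(J(a))\to H^q(\OO_M)$$
is zero for $q\geq1$, and is $F\mapsto F(o)$ for $q=0$.
\end{proposition}
\proof Choose $c$ general linear forms in $y$, and let $M_j$ be their zero locus
in $D_j$, for $j\leq a+1$. The lines through $o$ which meet the singular locus
of $Y$ depend on less than $c$ parameters, so none of them occurs in $M_j$. By
lemma \ref{smooth} and Bertini's theorem, $M_j$ is empty or smooth of dimension
$m_j-c$, and for $j\leq a$ the zero set of $v_j$ in $M_j$ is empty or of pure
codimension $\rho$. Note that $m_j-c\geq2c$ for $j\leq a$.

The cone over $M_0$ meets $X$, so $M_1$ is not empty. For $1\leq j<a$ the top
Chern class of $x^*A^\vee(-j)$ is not zero, so $M_j\neq\emptyset$ implies
$M_{j+1}\neq\emptyset$. For $j=a$ this class is zero, whereas a nonempty zero
set of codimension $\rho$ would give it a positive degree. So $v=v_a$ is
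surjective on a component $M$ of $M_a$.

Restrict $\Lambda$ to $M$. By (\ref{division}), a class of $H^q(J(a))$ gives a
class in $H^q(\OO_\Lambda)=H^q(\OO_M)$, which has the same restriction to all
the sections of $\Lambda$. The section $t=t_1$ gives the map of the statement.
On the section contracted to $o$, the class is pulled back from a point. \fin

\begin{corollary}\label{next}
With the same assumptions, let $F$ be a form of degree $a$ vanishing on $X$ and
not on $Y$. Then $Y\cap\{F=0\}$ is an envelope of $X$.
\end{corollary}
\proof Choose $o$ with $F(o)\neq0$. The section $dF$ of $A(a)$ has no zero on
$x(M)$, which has dimension at least $2c$. If its zero set were not empty, it
would have codimension at most $2c$ in $\PP^N$, and would meet $x(M)$. \fin

\section{Hodge cohomology with $h$ inverted}

\subsection{The operators $\theta$}

Our theorems will be proved by contradiction, starting from a sequence of
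varieties of the same codimension $c$ whose dimensions tend to infinity.

\begin{description}
\item[\sc Notations:] \ \\
{\it From now on, except in the statements of the theorems, in corollary
\ref{equiv} and in \S\ref{two}, varieties, complexes and numbers depend on an
index $\nu\in\mathbb{N}$ which is not written. We fix a nonprincipal ultrafilter
$\UU$ on $\mathbb{N}$, and a property is said to hold if it holds for all $\nu$
in a set of $\UU$. A constant is a number independent of $\nu$. A number is
bounded, written $O(1)$, if its absolute value is less than some constant. So a
bounded integer may be taken constant. We write $m\gg0$ if $m$ is larger than
every constant. We assume that $c$ is constant and $n\gg0$. Complex numbers,
such as the $b_i$, are viewed in the field $\mathbf{k}=\prod_\UU\CC$.}
\end{description}

Let $V$ be a smooth projective variety with $\dim V\gg0$, together with a finite
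morphism to $X$. Pullbacks to $V$ will not be written. A complex is a finite
complex of vector bundles on $V$, viewed in the derived category. Its length and
its ranks need not be bounded. For a complex $K$ and an integer $q$, bounded or
not, we put
$$\HH^q(K)=\varinjlim_p\ \prod_\UU H^{p+q}(V,\Omega_V^p\otimes K).$$
Here $p$ runs through the {\it constants}, and the transition maps are the
products with $h$. These $\mathbf{k}$-vector spaces have long exact sequences,
and graded commutative products
$\HH^q(K)\otimes\HH^{q'}(K')\to\HH^{q+q'}(K\otimes K')$. The class
$1\in\HH^0(\OO_V)$ is not zero, because $h$ is ample and $\dim V\gg0$.

We say that $K$ is {\it built from} a list of complexes if it is an iterated
extension, in a bounded number of steps, of bounded shifts of direct summands of
members of the list.

The Atiyah class $K\to\Omega_V^1\otimes K[1]$ is natural for the morphisms of
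the derived category, and additive on tensor products (Cf \cite{At}, \cite{BF}).
We normalize it to be $h$ on $\OO(1)$. Let $R$ be another complex. Applying the
opposite of the Atiyah class of $K$, and then the wedge product of forms, we go
from the step $p$ to the step $p+1$ of the limit defining $\HH^q(K\otimes R)$.
This commutes with $h$, so it defines an endomorphism
$$\theta_K:\HH^q(K\otimes R)\to\HH^q(K\otimes R).$$
It is natural in $K$ and $R$, hence compatible with the long exact sequences.
The operators of two distinct factors commute,
$\theta_{K\otimes K'}=\theta_K+\theta_{K'}$, and $\theta_{\OO(-j)}=j$.

\begin{lemma}\label{theta}
Let $B$ be a vector bundle on $V$ of constant rank $s$.
\begin{itemize}
\item[a)] If $B^\vee$ has roots $\beta_1,\dots,\beta_s$, then
$\prod(\theta_B-\beta_i)=0$ on $\HH^q(B\otimes R)$, and $\HH^q(B(j))=0$ unless
$j$ is one of the $\beta_i$.
\item[b)] For $j\neq0$, the product with $h$ is zero on
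$H^*(V,\Omega_V^*(j))$.
\item[c)] If $q$ is odd and $\alpha\in\HH^q(B)$, then $\alpha^{\otimes(s+1)}=0$.
\end{itemize}
\end{lemma}
\proof Up to normalization, the Atiyah class of a bundle is represented by the
curvature $\Theta$ of a Chern connection $\nabla'+\bar\partial$. Its entries are
$(1,1)$-forms, so they commute. The first assertion of a) is then the
Cayley--Hamilton theorem, as the coefficients of the characteristic polynomial
of $\Theta$ are the Chern forms.

If $\alpha$ is a $\bar\partial$-closed form with values in the bundle, then
$\Theta\wedge\alpha=\bar\partial\nabla'\alpha$ is exact. For $\OO(j)$ this gives
b). For $B(j)$ it gives $\theta_B=j$ on $\HH^q(B(j))$, whence the end of a).

In c), the class $\alpha^{\otimes(s+1)}$ is antisymmetric, so it comes from
$\bigwedge^{s+1}B=0$. \fin

\subsection{Minimal complexes}

A {\it minimal complex} is a complex $K$ on $\PP^N$ of the form
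$K^i=\bigoplus_jU^i_j\otimes\OO(-j)$, whose differentials are matrices of forms
of positive degree, and such that $K^i=0$ for $i$ less than some constant. If
$U^i_j\neq0$, we say that $(i,j)$ is a {\it term} of $K$, of {\it degree} $i$,
{\it twist} $j$ and {\it weight} $3j+2i$. The terms of twist at most $j$ form a
subcomplex $K_{\leq j}$, and the differential of $K_{\leq j}/K_{\leq j-1}$ is
zero. A tensor product of two minimal complexes is minimal.

\begin{lemma}\label{nakano}
Let $K$ be a minimal complex with no term $(i,j')$ such that $i\leq q+O(1)$ and
$j'\leq j$. If $\dim V-q\gg0$, then $\HH^q(K(j))=0$ on $V$.
\end{lemma}
\proof Fix $p$. A term $(i,j')$ contributes to $H^{p+q}(\Omega_V^p\otimes K(j))$
through $H^{p+q-i}(\Omega_V^p(j-j'))$. This is zero if $i>p+q$. Otherwise
$j-j'<0$ and $2p+q-i<\dim V$, so it is zero by the Akizuki--Nakano vanishing
theorem. \fin

\begin{lemma}\label{terms}
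Take $V=X$. Let $K$ be a minimal complex whose terms have weight at least $e$.
If $3j+2q\leq e+O(1)$ and $n-q\gg0$, then
$$\HH^q(K(j))=\prod_\UU U^q_j .$$
Under these identifications, the product of two classes is their tensor product
among the terms of the tensor product of the complexes.
\end{lemma}
\proof By lemma \ref{nakano}, the complex $(K/K_{\leq j})(j)$ has no $\HH$ in
the degrees $q+O(1)$.

Let us prove the same for $K_{\leq j-1}(j)$. Take $q'=q+O(1)$ and a class in
$H^{p+q'}(\Omega_X^p\otimes K_{\leq j-1}(j))$. By lemma \ref{theta} b), its
product with $h$ comes from $K_{\leq j-2}(j)$. Repeating this, its product with
$h^l$ comes from
$$H^{p+l+q'}(\Omega_X^{p+l}\otimes K_{\leq j-l-1}(j)).$$
Only the terms of degree at most $p+l+q'$ contribute to this group. Their weight
is less than $3j+2q'+2p-l$, so there is none when the constant $l$ is large.

Hence the two maps $K\leftarrow K_{\leq j}\to K_{\leq j}/K_{\leq j-1}$, twisted
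by $j$, induce isomorphisms on $\HH^q$. The last complex gives
$\bigoplus_iU^i_j\otimes H^{p+q-i}(\Omega_X^p)$, which is $U^q_j\otimes h^p$ by
Barth's theorem. The assertion on products follows from the inclusion
$K_{\leq j}\otimes K'_{\leq j'}\subset(K\otimes K')_{\leq j+j'}$. \fin

\section{The monad of the ideal of $X$}

In this section $Y\neq X$ is an envelope, and $a=a(Y)$. By Beilinson's theorem
(Cf \cite{Be}, \cite{EFS}), the sheaf $J$ on $\PP^N$ is quasi-isomorphic to a
complex $\MM$ with
$$\MM^i=\bigoplus_{j=0}^NH^{i+j}(J\otimes\Omega^j_{\PP^N}(j))\otimes\OO(-j),$$
whose differentials are matrices of forms of positive degree.

For $t<0$ and $q\leq n$ we have $H^q(J(t))=0$, by Kodaira's theorem on $X$ and
because $Y$ is a complete intersection of dimension more than $n$. The bundle
$\Omega^j_{\PP^N}(j)$ has a left resolution with a sum of copies of $\OO(-1-l)$
at the place $l$, for $0\leq l\leq N-j$. So $\MM^i\neq0$ implies $i+N\geq n+1$,
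that is $i\geq1-c$. Thus $\MM$ is a minimal complex.

\begin{description}
\item[\sc Notations:] \ \\
{\it The least weight of a term of $\MM$ is $e$. The restriction of $\MM$ to
$X$, which is the derived restriction of $J$, is $\JJ$.}
\end{description}

\begin{remark}\label{read}
If $j\geq0$ and $H^i(J(j))\neq0$, then $\MM$ has a term $(i,j')$ with
$j'\leq j$. If $(i,j)$ is a term of weight $e$, then $H^i(J(j))\neq0$. In
particular $i\geq0$ for such a term, and $e\geq0$.
\end{remark}
\proof For $j\geq0$ the bundles $\MM^i(j)$ have no higher cohomology, so their
global sections compute $H^*(J(j))$. This gives the first assertion. The
differential lowers the weight, so the sections $U^i_j$ of a term of weight $e$
are cycles. They are not boundaries, by minimality. \fin

\subsection{Comparison with the conormal bundle}

We know the terms of the tensor powers of $\JJ$, while the bound on the rank
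concerns $A$. The next lemmas let us go from one to the other.

\begin{lemma}\label{layers}
There is a distinguished triangle $T\to\JJ\to A$, where $T$ is built from the
bundles $A^{\otimes l}(-s)$ such that $1\leq l\leq c$, $s$ is a partial sum of
$a_1,\dots,a_r$, and $l\geq2$ or $s>0$.
\end{lemma}
\proof On $\PP^N$, the map ${\cal T}or_u(\OO_Y,\OO_X)\to{\cal T}or_u(\OO_X,\OO_X)$
is the inclusion $\bigwedge^uW\subset\bigwedge^u\NN^\vee$. So the cohomology
sheaf of $\JJ$ in degree $1-u$ is $\bigwedge^u\NN^\vee/\bigwedge^uW$. It is
filtered by the $\bigwedge^lA\otimes\bigwedge^{u-l}W$ with $l\geq1$. Take for
$T$ the truncation of $\JJ$ in negative degrees. \fin

\begin{lemma}\label{order}
A sum of a constant number $u\geq1$ of roots of $\NN$, repetitions allowed, is
never zero.
\end{lemma}
\proof Such a sum is a root of $\NN^{\otimes u}$. This bundle is ample of rank
$c^u\leq n$, so its top Chern class is not zero by \cite{BG}. \fin

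For two roots of $\NN$, write $\mu\prec\lambda$ when $\lambda-\mu$ is a sum as
in the lemma. This relation is transitive, and $\lambda\prec\lambda$ never
holds. So if $\mathrm{ht}(\lambda)$ is the number of roots $\mu\prec\lambda$,
then $\mu\prec\lambda$ implies $\mathrm{ht}(\mu)<\mathrm{ht}(\lambda)$.

\begin{lemma}\label{exchange}
Let $R$ be a complex on $V$ and $L$ a constant. If
$\HH^q(A^{\otimes L}\otimes R)\neq0$, there are a constant $L'\geq L$ and
integers $q'=q+O(1)$, $s\geq0$ such that
$$\HH^{q'}(\JJ^{\otimes L'}\otimes R(-s))\neq0 .$$
\end{lemma}
\proof By lemmas \ref{theta} and \ref{layers}, the operator $\theta$ of a factor
$A$, $T$ or $\JJ$ is killed by a nonzero polynomial over the algebraically
closed field $\mathbf{k}$. So the groups below are direct sums of joint
generalized eigenspaces, and the long exact sequences respect these
decompositions.

Let $(\lambda_1,\dots,\lambda_L)$ be a system of eigenvalues of the $L$ factors
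$A$ which occurs in $\HH^q(A^{\otimes L}\otimes R)$. The $\lambda_i$ are roots
of $A^\vee$. We argue by induction on the constant
$\sum_i(c+1)^{\mathrm{ht}(\lambda_i)}$, for all $L$, $R$ and $q$ together. The
case $L=0$ is trivial. Otherwise, apply the triangle of lemma \ref{layers} to
the first factor. The system occurs in one of the groups
$$\HH^q(\JJ\otimes A^{\otimes(L-1)}\otimes R),\qquad
\HH^{q+1}(T\otimes A^{\otimes(L-1)}\otimes R).$$

In the first case we conclude by induction, with the complex $\JJ\otimes R$ and
the system $(\lambda_2,\dots,\lambda_L)$.

In the second case, the system occurs in a group
$\HH^{q+O(1)}(A^{\otimes l}(-s)\otimes A^{\otimes(L-1)}\otimes R)$, with $l$ and
$s$ as in lemma \ref{layers}. Decomposing further under the $l$ new factors, we
find in it a system $(\mu_1,\dots,\mu_l,\lambda_2,\dots,\lambda_L)$ with
$$\mu_1+\dots+\mu_l+s=\lambda_1 .$$
As $l\geq2$ or $s>0$, every $\mu_i$ satisfies $\mu_i\prec\lambda_1$. As
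$l\leq c$, our constant has decreased. The number of factors has not decreased,
so we conclude by induction with $R(-s)$. \fin

\subsection{The terms of least weight}

\begin{proposition}\label{first}
Assume $e\leq3n/2+O(1)$. Then $a$ is finite, and every term of $\MM$ of weight
$e+O(1)$ has twist at least $a$. In particular $e\geq3a$.
\end{proposition}
\proof We work on $V=X$. Let $(i,j)$ be a term of weight $e+O(1)$. We have
$i\leq3n/4+O(1)$, so $\HH^i(\JJ(j))\neq0$ by lemma \ref{terms}. By lemmas
\ref{layers} and \ref{theta} a), $j$ is a nonempty sum of at most $2c$ roots of
$\NN$. So $j$ has only finitely many possible values in $\mathbf{k}$, and $j>0$
by lemma \ref{order}. Choose $(i,j)$ with the least possible $j$. It is enough
to prove that $j$ is a root of $A^\vee$.

If it is not, then $\HH^i(A(j))=0$, so $\HH^i(T(j))\neq0$. Lemmas \ref{layers}
and \ref{exchange} give
$$\HH^{i'}(\JJ^{\otimes L}(j-s))\neq0$$
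with $i'=i+O(1)$, $L\geq1$, $s\geq0$, and $L\geq2$ or $s>0$. The terms of
$\MM^{\otimes L}$ have weight at least $Le\geq e$, so lemma \ref{terms} shows
that $(i',j-s)$ is a term of $\MM^{\otimes L}$. It is a sum of $L$ terms of
$\MM$. Their weights are at least $e\geq0$, and add up to at most $e+O(1)$. So
each of them has weight $e+O(1)$, hence twist at least $j$. We get
$Lj\leq j-s$, which is absurd.

The inequality $e\geq3a$ follows, since a term of weight $e$ has nonnegative
degree. \fin

\begin{corollary}\label{bounded}
Assume $a\leq n/2+O(1)$. Every term $(i,j)$ of $\MM$ with $i$ bounded has
$j\geq a$. If moreover $j=a$ and $H^0(J(a))=0$, then $i\geq1$.
\end{corollary}
\proof Suppose $j\leq a$. Then $e\leq3j+2i\leq3a+O(1)$, so the proposition
applies and gives $e\geq3a$. Our term therefore has weight $e+O(1)$. It follows
that $j=a$, and then $i\geq0$. If $i=0$ its weight is $e$, and $H^0(J(a))\neq0$
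by remark \ref{read}. \fin

\begin{corollary}\label{negative}
Assume $a\leq n/2+O(1)$. Let $L,L'$ be constants, and $t<(L+L')a$. Then on any
$V$, and for any bounded $q$,
$$\HH^q(A^{\otimes L}\otimes\JJ^{\otimes L'}(t))=0 .$$
\end{corollary}
\proof By lemma \ref{exchange} we may assume $L=0$. The degrees of $\MM$ are at
least $1-c$, so a term of bounded degree of $\MM^{\otimes L'}$ is a sum of terms
of bounded degree of $\MM$. Its twist is at least $L'a$ by corollary
\ref{bounded}, and lemma \ref{nakano} applies. \fin

\section{Construction of the equations}

\begin{proposition}\label{equation}
Let $Y$ be an envelope such that $a=a(Y)$ satisfies $a\leq n/2+O(1)$ and
$m_a\gg0$. Then $H^0(J(a))\neq0$.
\end{proposition}
\proof Assume $H^0(J(a))=0$. We work on the variety $V=M$ of proposition
\ref{section}. Let $w$ be the composition $\JJ(a)\to A(a)\to\OO_M$, and complete
it into a triangle
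$$\GG\to\JJ(a)\stackrel{w}{\to}\OO_M\stackrel{\epsilon}{\to}\GG[1].$$
We will compute $\epsilon^{\otimes c}\in\HH^c(\GG^{\otimes c})$ in two ways.

\medskip
{\it The class $\epsilon^{\otimes c}$ is not zero.} Let $i_0\leq n$ be the
largest integer such that all the terms $(i,j)$ of $\MM$ with $i\leq i_0$ and
$j\leq a$ satisfy $j=a$ and $i\geq1$. By corollary \ref{bounded}, $i_0\gg0$. The
differential is zero on the terms $(i,a)$ with $i<i_0$, so they form a
subcomplex $\MM'$ of $\MM$. It is a direct sum of complexes $\OO(-a)[-i]$ with
$i\geq1$, and the inclusion of each of them is a class of $H^i(J(a))$.

By proposition \ref{section}, $w$ is zero on $\MM'(a)$. So it factors through
the pullback $K$ of $(\MM/\MM')(a)$ to $M$. We get a triangle
$$\GG'\to K\to\OO_M\stackrel{\epsilon'}{\to}\GG'[1]$$
and a map $\GG\to\GG'$ sending $\epsilon$ to $\epsilon'$.

The terms of bounded degree of $\MM/\MM'$ have twist more than $a$. By lemma
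\ref{nakano}, $\HH^q(K^{\otimes u})=0$ for bounded $q$ and constant $u\geq1$.
The same holds for $K\otimes\GG'^{\otimes l}$, which is built from these tensor
powers. Therefore the product with $\epsilon'$,
$$\HH^l(\GG'^{\otimes l})\to\HH^{l+1}(\GG'^{\otimes(l+1)}),$$
is injective for every constant $l\geq0$. Starting from $1\in\HH^0(\OO_M)$, we
obtain $\epsilon'^{\otimes c}\neq0$, so $\epsilon^{\otimes c}\neq0$.

\medskip
{\it The class $\epsilon^{\otimes c}$ is zero.} As $v$ is surjective, its kernel
$Q$ is a vector bundle of rank less than $c$. Lemma \ref{layers} gives a
triangle $T(a)\to\GG\to Q$. The image of $\epsilon^{\otimes c}$ in
$\HH^c(Q^{\otimes c})$ is zero by lemma \ref{theta} c).

The cone of $\GG^{\otimes c}\to Q^{\otimes c}$ is built from the complexes
$T(a)\otimes Q^{\otimes u}\otimes\GG^{\otimes(c-1-u)}$. Now $Q$ is built from
$A(a)$ and $\OO_M$, the complex $\GG$ from $\JJ(a)$ and $\OO_M$, and $T(a)$ from
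bundles $A^{\otimes l}(a-s)$ with $a-s<la$. So this cone is built from complexes
$A^{\otimes L}\otimes\JJ^{\otimes L'}(t)$ with $t<(L+L')a$. By corollary
\ref{negative}, the map $\HH^c(\GG^{\otimes c})\to\HH^c(Q^{\otimes c})$ is
bijective. Hence $\epsilon^{\otimes c}=0$, a contradiction. \fin

\begin{proposition}\label{tower}
Assume $c\geq3$, and let $k$ be a positive integer such that
$$k\leq\frac{n}{c-1}+O(1),\qquad n-(c-2)k-\min(k,a(\PP^N))\gg0 .$$
There is an envelope $Y$ whose degrees are the roots of $\NN$ lying in
$\{1,\dots,k\}$, with their multiplicities, and such that $H^i(J(j))=0$ for all
$i,j\geq0$ with $i+j\leq k$.
\end{proposition}
\proof We add the equations by increasing degree, starting from $\PP^N$. Suppose
that $Y$ has been constructed for the $r$ least positive integral roots
$a_1\leq\dots\leq a_r$, and that $a=a(Y)\leq k$. Then, also when $r=0$,
$$m_a=N-1-(c-1)a+\sum_{i=1}^r(a-a_i)\ \geq\ n-(c-2)a-a(\PP^N)\gg0 .$$
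As $c\geq3$, we have $a\leq n/2+O(1)$. Proposition \ref{equation} gives a
nonzero section of $J(a)$. It comes from a form of degree $a$, since $Y$ is a
complete intersection, and corollary \ref{next} gives the next envelope. After
at most $c$ steps we have $a(Y)>k$.

If $Y=X$ there is nothing more to prove. Otherwise suppose $H^i(J(j))\neq0$ with
$i,j\geq0$ and $i+j\leq k$. Remark \ref{read} gives $e\leq3k$. Then proposition
\ref{first} gives $e\geq3a(Y)>3k$, which is absurd. \fin

We can now come back to a single variety.

\begin{theorem}\label{structure}
For each $c\geq3$ there is a constant $C(c)$ with the following property. Let
$X\subset\PP^N$ be smooth and connected, of codimension $c$ and dimension
$n\geq k(c-1)+C(c)$, where $k\geq1$. Then $X$ lies in a complete intersection
$Y$, smooth along $X$, whose degrees are the roots of $\NN$ in $\{1,\dots,k\}$
with their multiplicities, and
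$$H^0(\II_X(j))=H^0(\II_Y(j))\quad\mbox{for } j\leq k,$$
$$H^i(\II_X(j))=0\quad\mbox{for } i\geq1,\ j\geq0,\ i+j\leq k .$$
\end{theorem}
\proof Otherwise there is a sequence of counterexamples with $n-k(c-1)\gg0$, and
proposition \ref{tower} applies to it. As $Y$ is a complete intersection,
$H^i(\II_Y(j))=0$ for $1\leq i\leq n$. The sequence
$0\to\II_Y\to\II_X\to J\to0$ then gives the conclusions for all $\nu$ in a set
of $\UU$, a contradiction. \fin

This yields a criterion of the kind conjectured by Gruson and Peskine (Cf
\cite{GP}, conjecture 5.7), with an error term depending on $c$ instead of $k$.

\begin{corollary}\label{equiv}
Under the assumptions of theorem \ref{structure}, with $C(c)\geq3c$, the
following are equivalent:
\begin{itemize}
\item[1)] $X$ lies on no hypersurface of degree $k$,
\item[2)] $c_c(\NN(-j))\neq0$ for $j=1,\dots,k$,
\item[3)] the $(k+1)$-secant lines to $X$ fill $\PP^N$.
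\end{itemize}
\end{corollary}
\proof The theorem gives $1)\Rightarrow2)$, remark \ref{fill} gives
$2)\Rightarrow3)$, and B\'ezout's theorem gives $3)\Rightarrow1)$. \fin

\section{Application to higher normality}

\subsection{Codimension at least $3$}

Close to Zak's bound, the family $M$ may be too small for proposition
\ref{equation}. In odd cohomological degree, we can use a class of
$H^i(\II_X(j))$ in place of $\epsilon$.

\begin{theorem}\label{odd}
For all integers $c\geq3$ and $\gamma\geq0$ there is an integer $n_0(c,\gamma)$
with the following property. If $X\subset\PP^N$ is smooth and connected, of
codimension $c$ and dimension $n\geq n_0(c,\gamma)$, then
$$H^i(\II_X(j))=0\quad\mbox{for $i$ odd, } j\geq0,\ i+j\leq\frac{n}{c-1}+\gamma .$$
\end{theorem}
\proof Take a sequence of counterexamples with $n\gg0$, and put
$k=\lfloor n/(c-1)\rfloor+\gamma$. We use the envelope $Y=\PP^N$, so that
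$J=\II_X$, $A=\NN^\vee$ and $a=a(\PP^N)$. By remark \ref{read}, after lowering
$j$, the complex $\MM$ has a term $(i,j)$ with $i\geq1$ odd and $i+j\leq k$. So
$e\leq3k$, and proposition \ref{first} gives
$$3a\leq e\leq3j+2i\leq3k .$$

The second assumption of proposition \ref{tower} must fail, since that
proposition would give the vanishing as in the proof of theorem \ref{structure}.
Therefore
$$a\geq n-(c-2)k-O(1)\geq k-O(1).$$
It follows that our term has weight $e+O(1)$. Hence $j\geq a$ by proposition
\ref{first}, and $i\leq k-a$ is bounded.

We work on $V=X$. By lemma \ref{terms}, a nonzero vector of $U^i_j$ gives a
class $\alpha\in\HH^i(\JJ(j))$. The same lemma applies to $\MM^{\otimes(c+1)}$,
whose weights are at least $(c+1)e$, and shows that
$\alpha^{\otimes(c+1)}\neq0$. Consider the map
$$\JJ(j)^{\otimes(c+1)}\to A(j)^{\otimes(c+1)}.$$
As $i$ is odd and $A$ has rank $c$, it sends $\alpha^{\otimes(c+1)}$ to zero, by
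lemma \ref{theta} c).

On the other hand, $r=0$, so lemma \ref{layers} shows that the cone of this map
is built from complexes $A^{\otimes L}\otimes\JJ^{\otimes L'}((c+1)j)$ with
$L+L'\geq c+2$. Since $k\gg0$ and $a\geq k-O(1)$, we have $(c+1)j<(c+2)a$. By
corollary \ref{negative}, the map is injective on $\HH^{(c+1)i}$. This is a
contradiction. \fin

Taking $i=1$ and $\gamma=0$, we see that for $c\geq3$ the varieties on the
boundary $n=(k+1)(c-1)$ which are not $k$-normal have their dimension bounded in
terms of $c$.

\subsection{Codimension $2$}\label{two}

Here Zak's range goes beyond the bound $n/2$ used in section 3. We use instead a
theorem of Ran \cite{R1}: {\it a smooth subvariety of $\PP^{m+2}$ of dimension
$m\geq2$ and degree $d$, with $\det\NN=\OO(w)$ and $w\geq m+d/m$, is a complete
intersection.} The idea of extending sections along secant lines is also his (Cf
\cite{R2}).

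\begin{proposition}\label{codim2}
If $c=2$, $n\geq6$ and $0\leq k\leq n-2$, then $X$ is $k$-normal.
\end{proposition}
\proof The Picard group of $X$ is generated by $h$ (Cf \cite{Ha}), so
$w=b_1+b_2$ is an integer, and $d=b_1b_2$. Suppose that a root lies in
$\{1,\dots,k\}$. Then both roots are positive integers, say $b_1\leq b_2$, and
$m=\min(n,b_2)$ lies between them. So $w\geq m+d/m$. If $m=1$, then $X$ is
linear. Otherwise a general linear section of dimension $m$ is a complete
intersection by Ran's theorem, hence so is $X$.

We may thus assume, by remark \ref{fill}, that the $(k+1)$-secant lines fill
$\PP^N$. Let $s\in H^0(\OO_X(k))$.

We first show that on any divisor $\Gamma\subset\ell\cap X$ of degree $k+2$ of a
line $\ell$, the section $s$ agrees with a form of degree $k$ on $\ell$. This is
clear if $\ell\subset X$. Otherwise take $o\in\ell-X$ and $Y=\PP^N$. Over
$D_{k+2}$, the restriction of $s$ to $\{g=0\}$ is a polynomial in $t$ of degree
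at most $k+1$, whose coefficient of $t^{k+1}$ is a section of $\OO(-1)$. All the
components of $D_{k+2}$ have dimension at least $m_{k+2}=n-1-k\geq1$, so this
coefficient vanishes at every point.

Let $U$ be the projective scheme of the triples $(\ell,\Gamma,z)$, where
$\Gamma\subset\ell\cap X$ has degree $k+1$ and $z\in\ell$. The map
$\phi:(\ell,\Gamma,z)\mapsto z$ is onto $\PP^N$. Interpolating $s$ on $\Gamma$
and evaluating at $z$ gives a section $f$ of $\phi^*\OO(k)$. If $z\in X$, its
value is $s(z)$. This is clear for $z\in\Gamma$, and otherwise it follows from
the previous paragraph applied to $\Gamma+z$.

Choose a subvariety $U'\subset U$ which is generically finite over $\PP^N$, of
degree $\delta>0$. As $\PP^N$ is normal, the characteristic polynomial of
$f_{|U'}$ is $\xi^\delta-P_1\xi^{\delta-1}+\dots\pm P_\delta$, where $P_l$ is a
form of degree $lk$. It is a power of the minimal polynomial, so its zero set in
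the total space of $\OO(k)$ is the image of $U'$. At a point $z\in X$ all its
roots are therefore equal to $s(z)$, and $s$ is the restriction of $P_1/\delta$.
\fin

Theorem \ref{odd} for $i=1$ and proposition \ref{codim2} together give:

\begin{theorem}\label{main}
For each $c\geq2$ there is an integer $n_0(c)$ such that every smooth connected
complex projective variety $X\subset\PP^{n+c}$ of dimension $n\geq n_0(c)$ is
$k$-normal for all $k\geq0$ with $n>(k+1)(c-1)$.
\end{theorem}

\end{document}
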